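\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zb}{\overline{\Z}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}

\title{Higman embeddings into amenable groups of type $F_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $n$, every recursively presented amenable group embeds in an amenable group of type $F_n$, and every countable amenable group embeds in an amenable group of type $FP_n$. The same holds for elementary amenable groups, where $n=\infty$ is impossible. The proof places the given group in a stabilizer of a countable symbolic system, and shows that a stabilized topological full group of this system is of type $F_n$.
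\end{abstract}

\section{Introduction}

\subsection{Finite descriptions}

Symbolic dynamics and combinatorial group theory share a basic problem: given an object defined by a recursively enumerable list of constraints, recover it from an object defined by finitely many. In dynamics one asks for a cover by a subshift of finite type (SFT). Simulation theorems \cite{Ho09,Ba19} produce such covers, and Grigorchuk and Salo \cite{GS24} used simulation to cover the standard actions of the first Grigorchuk group $\mathcal G$. In group theory one asks for a finitely presented overgroup, and Higman's theorem \cite{Hi61} provides one for every recursively presented group.

Finite presentability is the second step of a hierarchy. A group is of \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton, and of \emph{type $FP_n$} if the trivial module has a projective resolution that is finitely generated in degrees at most $n$. Leary \cite{Le18} embedded every countable group in a group of type $FP_2$. Whether Higman's theorem extends to type $F_3$ was open until very recently, see \cite{FZ26}. Bartholdi and Mikhailov \cite{BM26} extended the theorems of Higman and Leary to all $n$, and a group of type $F_\infty$ containing all finitely presented groups was constructed in \cite{OAa}.

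\subsection{Amenable overgroups}

In both subjects the amenable case is the delicate one. Many nonamenable groups admit SFT covers for all their effective actions, while amenable groups such as $\mathcal G$ do not, see \cite{GS24}. Likewise, the universal groups just mentioned contain free subgroups. Published embeddings into finitely presented amenable groups use special structure, such as being metabelian \cite{Ba73}. For $\mathcal G$, Grigorchuk \cite{Gr98} used Lysenok's substitution, which also defines the subshift studied in \cite{GS24}.

Olshanskii and Osin \cite[Problem 1.7]{OO13} asked whether every recursively presented countable amenable group embeds in a finitely presented amenable group. Our subject is this problem in all dimensions: do higher finiteness properties of an amenable group place any further restriction on its subgroups?

\subsection{Full groups}

Topological full groups turn symbolic systems into groups. For minimal $\Z$-subshifts they are amenable \cite{JM13}. Some countable systems give elementary amenable groups with good finiteness properties, namely Houghton's groups \cite{Br87} and their analogues on orthants \cite{BS16}. A finitely presented simple amenable full group was found in \cite{OAb}. There, local relations are shown to present a central extension, and the kernel is controlled by the Schur multiplier.

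We follow this two-step strategy in every dimension. The central extension is replaced by a coset complex in the style of Volodin's $K$-theory \cite{Su81}, and the multiplier by homology groups, which we control using a theorem of Li \cite{Li25}.

Our system is countable, and it performs a computation on a single integer. This integer is stored as a weighted sum of many counters. The effect is that a subgroup which sees only a few counters knows nothing about the computation, and resembles a Houghton group. Most of the work goes into showing that, up to dimension $n$, the whole group is assembled from such subgroups.

\subsection{Results}

A countable group is \emph{recursively presented} if it has a presentation with generators $x_0,x_1,\ldots$ and a recursively enumerable (r.e.) set of relators. A group is \emph{elementary over $K$} if it lies in the smallest class that contains $K$, the finite groups and the abelian groups, and is closed under subgroups, extensions and directed unions.

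\begin{theorem}\label{thm:Main}
For every $n$, every recursively presented group $K$ embeds in a group of type $F_n$ that is elementary over $K$.
\end{theorem}

\begin{corollary}\label{cor:Main}
Let $n\geq2$. A finitely generated group embeds in an amenable group of type $F_n$ if and only if it is amenable and recursively presented. The same holds with ``amenable'' replaced by ``elementary amenable'', or by ``without nonabelian free subgroups''.
\end{corollary}

Indeed, these classes are closed under the operations above, and finitely generated subgroups of finitely presented groups are recursively presented. The problem of Olshanskii and Osin concerns $n=2$; the point of Theorem~\ref{thm:Main} is that $n$ is arbitrary. The proof does not use the embedding theorems of \cite{Hi61,BM26,OAa}. There is also a homological version, with no computability assumption.

\begin{theorem}\label{thm:FP}
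For every $n$, every countable group $K$ embeds in a group of type $FP_n$ that is elementary over $K$.
\end{theorem}

\begin{corollary}
For every $n$ there are
\begin{itemize}
\item an elementary amenable group of type $F_n$ with undecidable word problem,
\item an amenable group of type $F_n$ containing the topological full group of Lysenok's subshift,
\item continuum many elementary amenable groups of type $FP_n$.
\end{itemize}
\end{corollary}

For the first item, embed Kharlampovich's solvable group \cite{Kh81}. For the second, the subshift is minimal with decidable language \cite{GS24}, so its full group is amenable \cite{JM13} and recursively presented. For the third, there are continuum many finitely generated solvable groups, and a countable group contains only countably many of them.

Both theorems fail for $n=\infty$. An elementary amenable group of type $FP_\infty$ has a bound on the orders of its finite subgroups \cite{Kr93}, so it cannot contain the lamplighter group. We do not know the answer to the following.

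\begin{question}
Does every recursively presented amenable group embed in an amenable group of type $F_\infty$? Does $\mathcal G$?
\end{question}

\subsection{Structure of the paper}

Section~\ref{sec:Prelim} fixes terminology. In Section~\ref{sec:Group} we attach a group $\Gamma(\GG)$ to a groupoid $\GG$, and in Section~\ref{sec:Basic} we prove four general lemmas about such groups. Sections~\ref{sec:Sim} and~\ref{sec:System} construct the groupoid, and Section~\ref{sec:Local} describes it locally. Sections~\ref{sec:FP} and~\ref{sec:Pres} finish the proof of Theorem~\ref{thm:Main}, and Section~\ref{sec:Countable} deduces Theorem~\ref{thm:FP}.

\section{Preliminaries}\label{sec:Prelim}

We fix $n\geq2$ throughout. We write $\N=\{0,1,\ldots\}$, and $\Zb=\Z\cup\{\pm\infty\}$ with its compact topology. In a product of simplicial complexes, a set of pairs is a simplex if both of its projections are. This product is naturally homotopy equivalent to the topological one.

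A group is of type $F_n$ if and only if it is finitely presented and of type $FP_n$. We use two standard criteria.
\begin{itemize}
\item A module $W$ is of type $FP_n$ if and only if $\varinjlim\mathrm{Ext}^k(W,M_\lambda)=0$ for all $k\leq n$ and all directed systems of modules with $\varinjlim M_\lambda=0$ \cite{Bi81}.
\item Let a group act with cell stabilizers of type $F_n$ on an increasing union of cocompact complexes $S_\rho$. Suppose that for every $\rho$ there is $\rho'$ such that every map from a finite complex of dimension at most $n$ to $S_\rho$ is null-homotopic in $S_{\rho'}$. Then the group is of type $F_n$ \cite{Br87}.
\end{itemize}

Let $(G_\alpha)$ be subgroups of $G$, indexed monotonically by a finite poset. Their \emph{coset complex} $\Delta$ is the order complex of the poset of pairs $(\alpha,gG_\alpha)$. The action of $G$ on it is cocompact, with stabilizers conjugate to the $G_\alpha$. Suppose the index poset has meets and $G_{\alpha\wedge\beta}=G_\alpha\cap G_\beta$. By the nerve theorem, we may then replace $\Delta$ by the complex whose simplices are the finite subsets of the cosets $gG_\alpha$. It is connected if and only if the $G_\alpha$ generate $G$, and in that case $\pi_1(\Delta)$ is the kernel of $\mathrm{colim}\,G_\alpha\to G$ \cite{AH93}.

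A tower of groups $W_1\to W_2\to\cdots$ \emph{essentially} has a property if the image of $W_r$ in $W_{f(r)}$ has it, for a function $f$ \emph{depending only on $n$}. For a Serre class of modules, being essentially in the class passes to subtowers, quotients and extensions. Some of our towers are defined only for $r\leq r_*$, and statements about them are made when $f(r)\leq r_*$. The number of such functions that we compose depends only on $n$. So we may and do fix in advance a sufficiently large $r_*$, depending only on $n$.

Groupoids are Hausdorff and \'etale, with nonempty compact zero-dimensional unit space. A \emph{bisection} is an open set of arrows on which source and range are injective. A \emph{pullback} of $\GG$ is the groupoid induced on a finite disjoint union of clopen subsets of its unit space. Subgroupoids are open and contain all units. We write $H_*(\GG)$ for groupoid homology with integer coefficients. It has a long exact sequence for every open invariant set of units. For a discrete groupoid it is the direct sum, over the orbits, of the homology of the isotropy groups. For a pullback of a space (a groupoid consisting of units) it vanishes in positive degrees. See \cite{Li25} and the references there.

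\section{The group $\Gamma(\GG)$ and its homology}\label{sec:Group}

Let $I=\{0,\ldots,n\}\times\N$, and call its elements \emph{layers}. Houghton's group $\HH$ consists of the permutations of $I$ that are eventually a translation on each of the $n+1$ rays. It is of type $F_n$ \cite{Br87}.

Let $\GG$ have unit space $X$. We work with bisections of $\GG\times(I\times I)$, which has unit space $X\times I$. A compact bisection with disjoint source and range defines a \emph{transposition}, which exchanges them and is the identity elsewhere. Let $N_0(\GG)$ be the group generated by the transpositions, and let $\Gamma_0(\GG)=N_0(\GG)\HH$, where $\HH$ permutes the layers.

Put $m=(n+2)!$. Replacing each layer $(a,i)$ by the $m$ layers $(a,mi+j)$, $0\leq j<m$, and acting in the same way for each $j$, defines an injective endomorphism $\delta$ of $\Gamma_0(\GG)$. Our group is the ascending HNN extension
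\[ \Gamma(\GG)=\langle\,\Gamma_0(\GG),\delta\mid \delta g\delta^{-1}=\delta(g)\,\rangle. \]
It has the normal subgroup $N(\GG)=\bigcup_j\delta^{-j}N_0(\GG)\delta^j$, with quotient $\Z[1/m]^n\rtimes\Z$. This quotient does not depend on $\GG$, so coset complexes formed with the groups $\Gamma(\cdot)$ coincide with those formed with the groups $N(\cdot)$.

The purpose of $\delta$ is to remove the homology of the symmetric groups. Call a $\Z[\delta^{\pm1}]$-module $W$ \emph{small} if $W=\bigcup_j\delta^{-j}W_0$ for a finitely generated subgroup $W_0$ with $\delta W_0\subset W_0$. Equivalently, $W$ is the direct limit of a finitely generated abelian group under an endomorphism. Small modules form a Serre class closed under $\otimes$ and $\mathrm{Tor}$, and the homology groups of $K(W,i)$ are small when $W$ is. We regard small modules as $\Gamma(\GG)$-modules through $\Gamma(\GG)\to\langle\delta\rangle$.

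\begin{lemma}\label{lem:Homology}
If $H_i(\GG)$ is finitely generated (resp.\ zero) for $2\leq i\leq n+1$, then $H_i(N(\GG))$ is small (resp.\ zero) for $1\leq i\leq n+1$.
\end{lemma}

\begin{proof}
Let $F$ be the group of all bisections with source and range $X\times I$ that are the identity outside finitely many layers. For $g\in F$, the block sum $g\oplus g^{-1}$ is a product of two transpositions, so $[F,F]\leq N_0(\GG)$ as in Whitehead's lemma. Since $m$ is even, $\delta$ takes a transposition to a product of an even number of conjugate involutions, so $\delta(N_0(\GG))\leq[F,F]$. Thus $N(\GG)$ is the direct limit of $[F,F]$ under $\delta$.

Let $\mathbf K$ be the $K$-theory spectrum of the symmetric monoidal groupoid of compact open subsets of $X\times I$ and bisections between them. Li's theorem \cite{Li25} states that $H_i(\mathbf K)\cong H_i(\GG)$. By the group completion theorem \cite{RW13}, $BF^+\simeq\Omega_0^\infty\mathbf K$, so $B[F,F]^+$ is the universal cover of this space. Being an $m$-fold block sum, $\delta$ induces multiplication by $m$ on its homotopy groups.

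The stable homotopy groups of spheres in degrees $1,\ldots,n+1$ vanish after inverting $m$. Hence $N(\GG)$ has the homology of a simply connected space whose $i$th homotopy group, for $2\leq i\leq n+1$, is $H_i(\GG)[1/m]$ with $\delta$ acting by $m$. Now apply the Serre spectral sequence to its Postnikov tower.
\end{proof}

\begin{lemma}\label{lem:HNN}
If $\Gamma_0(\GG)$ is of type $F_n$, then $\Gamma(\GG)$ is finitely presented and every small module is of type $FP_n$ over it.
\end{lemma}

\begin{proof}
The first claim is clear. With $W_0$ as above, let $W'$ be the $\Gamma(\GG)$-module induced from the trivial $\Gamma_0(\GG)$-module $W_0$. It is of type $FP_n$. The endomorphism $g\otimes w\mapsto g\otimes w-g\delta^{-1}\otimes\delta w$ of $W'$ is the boundary map of the Bass--Serre tree, with coefficients that increase to $W$ toward the fixed end. So it is injective with cokernel $W$.
\end{proof}

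\section{Basic constructions on full groups}\label{sec:Basic}

\subsection{The coinvariant lemma}

\begin{lemma}\label{lem:Coinv}
Let $\Delta_r$ be a tower of connected coset complexes of a group $G$, whose index posets have least elements, and let $\delta$ be an automorphism of $G$ preserving all the $G_\alpha$. Suppose that $H_i(G_\alpha)=0$ and $H_i(G)$ is small (resp.\ zero) for $1\leq i\leq n+1$. Let $1\leq k\leq n$. If $G$ acts essentially trivially on $H_q(\Delta_r)$ for all $q\leq k$, then $H_k(\Delta_r)$ is essentially small (resp.\ zero).
\end{lemma}

\begin{proof}
The Borel construction of $\Delta_r$ is the homotopy colimit of the $BG_\alpha$ over a contractible poset. So the spectral sequence $E^2_{pq}=H_p(G;H_q(\Delta_r))$ converges to zero in degree $k$. By induction on $k$ and universal coefficients, the sources $E^2_{k+1-q,q}$, $q<k$, of the differentials into $E^2_{0k}$ are essentially small (resp.\ zero). Hence so is $E^2_{0k}=H_k(\Delta_r)_G$. By assumption, $H_k(\Delta_r)\to H_k(\Delta_{f(r)})$ factors through these coinvariants.
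\end{proof}

\subsection{The few-variables lemma}

\begin{lemma}\label{lem:Few}
Let $A$ be a group with $H_i(A)=0$ for $1\leq i\leq n+1$, and let $X=\prod_{c\in C}X_c$ be a finite product of profinite sets. In the group $C(X,A)$ of locally constant functions, let $G_F$ consist of those depending only on the coordinates in $F$. Let $\Delta_r(X)$ be the coset complex of the $G_F$ with $|F|\leq r$. Then $\Delta_1(X)$ is connected, and $\pi_1(\Delta_r(X))$ and $H_k(\Delta_r(X))$, $1\leq k\leq n$, are essentially trivial.
\end{lemma}

What matters is that the bounds do not depend on the number of variables.

\begin{proof}
By passing to a directed union, we may assume $X$ is finite. Since $A$ is perfect, the copies of $A$ supported on $U$ and $V$ have as commutator the copy supported on $U\cap V$. This gives connectedness.

We treat $H_k$ by induction on $k$, for all $X$ at once. By Lemma~\ref{lem:Coinv} with $\delta=1$, it suffices to show that for each $x\in X$, the copy $A_x$ of $A$ supported at $x$ acts essentially trivially. The idea is to set the variables equal to their values at $x$, one at a time.

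Let $e_c$ be the endomorphism of $A^X$ that substitutes $x_c$ for the variable $c$. It preserves every $G_F$. Write $X=X'\sqcup X''$, where $X'$ is the set on which the variable $c$ equals $x_c$. (If $X''$ is empty, $e_c$ is the identity.) We have inclusions
\[ \Delta_r(X)\subset\Delta_r(X')\times\Delta_r(X'')\subset\Delta_{2r+1}(X). \]
Let $z\in H_k(\Delta_r(X))$. The classes $z$ and $e_cz$ have the same projection to $\Delta_r(X')$, and by induction the mixed K\"unneth terms essentially vanish. So after a bounded increase of $r$, the class $z-e_cz$ comes from $\{1\}\times\Delta_r(X'')$. Since $\Delta_r(X')$ is connected, it is then fixed by $A^{X'}\supset A_x$.

Now $e_cz$ lies in the original group $H_k(\Delta_r(X))$, so we can treat the next variable with the same bound. After all substitutions we reach a class carried by the simplex $A$ of constant functions, which is zero. Thus $z$ is a sum of classes fixed by $A_x$.

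For $\pi_1$, let $\widetilde G_r(X)$ be the colimit of the $G_F$, $|F|\leq r$. We have homomorphisms $\widetilde G_r(X)\to\widetilde G_r(X')\times\widetilde G_r(X'')\to\widetilde G_{2r+1}(X)$. Let $R_{c,x_c}$ be the normal closure in $\widetilde G_r(X)$ of the copy of $A$ supported on $X'$. It maps into the first factor, while $(e_cz)^{-1}z$ maps into the second for every $z$. Telescoping as before, each $z\in\pi_1(\Delta_r(X))$ commutes in $\widetilde G_{2r+1}(X)$ with $\bigcap_cR_{c,x_c}$.

These intersections generate $\widetilde G_r(X)$ as $x$ varies. Indeed, this group is perfect and equals $\prod_{v\in X_c}R_{c,v}$ for each $c$, and we can expand an iterated commutator with one entry for each $c$. So $\pi_1$ is essentially abelian. As $H_1$ is essentially zero, $\pi_1$ is essentially trivial.
\end{proof}

\subsection{The particle lemma}

Let $\A_1\subset\A_2\subset\cdots$ be finite meet-semilattices indexing subgroupoids $\GG_\alpha$ of $\GG$ monotonically, with $N(\GG_{\alpha\wedge\beta})=N(\GG_\alpha)\cap N(\GG_\beta)$. Suppose that any $\alpha\in\A_r$ and $\beta\in\A_s$ have an upper bound in $\A_{r+s}$. For a unit $x$, let $\Lambda_r^x$ be the complex whose vertices are the arrows with range $x$, and whose simplices are the finite subsets of the sets $a\GG_\alpha$, $\alpha\in\A_r$.

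\begin{lemma}\label{lem:Particle}
Suppose all the $\Lambda_r^x$ are $n$-connected, and let $\Delta_r$ be the coset complex of the $N(\GG_\alpha)$, $\alpha\in\A_r$. Then $\Delta_1$ is connected, $N(\GG)$ acts essentially trivially on $H_k(\Delta_r)$ for $k\leq n$, and $\pi_1(\Delta_r)$ is essentially abelian.
\end{lemma}

\begin{proof}
The $\GG_\alpha$ with $\alpha\in\A_1$ generate $\GG$. Using spare layers, a transposition along a product of bisections is a word in transpositions along the factors. So $\Delta_1$ is connected. Similarly, $N(\GG)$ and each $N(\GG_\alpha)$ are normally generated by $N(X)$, where $X$ is the groupoid of units.

Take the model of $\Delta_r$ with vertex set $N(\GG)$. Let $L$ be a finite connected subcomplex of dimension at most $n$ containing $1$. After conjugating by any large power of $\delta$, its vertices lie in $N_0(\GG)$ and are supported on a finite set $J$ of layers. Fix $j\in J$, $j'\notin J$ and $x\in X$.

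We claim that $x$ has a neighborhood $U$ with the following property. If $\theta$ exchanges $U'\times\{j\}$ with $U'\times\{j'\}$ along units, where $U'\subset U$ is clopen, then left multiplication by $\theta$ on $L$ is homotopic to the inclusion in $\Delta_{(2n+3)r}$, with the base point moving along the edge $\{1,\theta\}$.

Such $\theta$ generate $N_0(X)$. So the claim shows that $N(X)$, and hence its normal closure, acts trivially on the image of $H_k(\Delta_r)$. In the same way, the image of $\pi_1(\Delta_r)$ is central in the image of $\mathrm{colim}_{\A_r}N(\GG_\alpha)$. This proves the lemma.

The idea for the claim is to make a particle in the layer $j'$ follow the particle $(x,j)$, after which exchanging the two costs nothing. For a vertex $g$ of $L$, let $\varphi(g)\in\GG$ be the arrow of $g$ with range $(x,j)$. Then $\varphi:L\to\Lambda_r^x$ is simplicial, and null-homotopic in a finite subcomplex $D$. So on a subdivision of $L$ there are based simplicial maps $h_0,\ldots,h_T$ to $D$, such that $h_0$ approximates $\varphi$, consecutive maps are contiguous, and $h_T$ is constantly $x$. Extend the vertices of $D$ to bisections with a common clopen range $U$. Take $U$ so small that each $g$ is given by the bisection $\varphi(g)$ over $U\times\{j\}$, and that the relations $a^{-1}b\in\GG_\alpha$ between vertices of $D$ persist over $U$.

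A \emph{slot of color $a\in D$} is a copy of the source of $a$, placed in its own layer outside $J$. The symmetric group $\Sigma$ of a finite set of slots embeds in $N_0(\GG)$ by means of the bisections $a^{-1}b$. We take a main particle, whose home is the slot $U\times\{j'\}$ of color $x$. For each $1\leq t\leq T$ and each oriented edge $(a,b)$ of $D$, we take a particle $(t,a,b)$ whose home is a slot of color $a$.

Let $p=(a_0,\ldots,a_T)$ be a path in $D$, possibly with pauses, ending at $a_T=x$. Assign to the main particle the color $a_0$. Assign to $(t,a,b)$ the color $b$ if $(a_{t-1},a_t)=(a,b)$, and $a$ otherwise. Since $a_0+\sum_t(a_t-a_{t-1})=x$ as a formal sum, each color is used as often as at home. So we can choose $c(p)\in\Sigma$ whose inverse takes every particle from its home to a slot of its assigned color. For the constant path take $c(p)=1$.

Let $\Pi\subset|D|^{T+1}$ be the union of the cells $\tau_0\times\cdots\times\tau_T$ such that $\tau_T=\{x\}$ and each $\tau_{t-1}\cup\tau_t$ is a simplex. In a cell of dimension at most $n+1$, at most $n+1$ factors are not vertices. So on this cell, particles change color only within at most $2n+2$ simplices of $D$, and $c$ maps its vertices into a single simplex of $\Delta_{(2n+2)r}$. Thus $c$ extends multilinearly to the $(n+1)$-skeleton of $\Pi$.

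The map $(h_0,\ldots,h_T):|L|\to\Pi$ is null-homotopic: replace the first $t$ entries by $h_t$, for $t=1,\ldots,T$ in turn. Make the map cellular without leaving its carrying cells, make the homotopy cellular, and compose with $c$. We get a map $\gamma:|L|\to\Delta_{(2n+2)r}$ with a based null-homotopy, both using only layers outside $J$.

Elements supported on disjoint sets of layers commute, so multiplication is simplicial on the product of the corresponding complexes. Hence the inclusion of $L$ is based homotopic in $\Delta_{(2n+3)r}$ to $y\mapsto y\gamma(y)$. For $y$ in a simplex $\sigma$, the point $y\gamma(y)$ is carried by vertices $g\,c(p)$ with $g\in\sigma$ and $a_0\in\varphi(\sigma)$. For such a vertex,
\[ \theta\,g\,c(p)=g\,c(p)\,\theta', \]
where $\theta'$ is a transposition along part of $\varphi(g)^{-1}a_0$. If $\sigma$ lies in a coset of $N(\GG_\alpha)$, then $\theta'\in N(\GG_\alpha)$. Therefore $y\gamma(y)$ and $\theta y\gamma(y)$ lie in a common simplex of $\Delta_{(2n+3)r}$, and the linear homotopy proves the claim.
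\end{proof}

\subsection{The orthant lemma}

An \emph{orthant groupoid} is a finite disjoint union of pullbacks of groupoids $L\ltimes\Zb^d$, where $L$ is free abelian of finite rank and acts through a homomorphism $L\to\Z^d$ with finite cokernel. The next lemma is a relative of the results of \cite{BS16}. The argument with elementary intervals follows \cite{St92,FMWZ}.

\begin{lemma}\label{lem:Orthant}
If $\FF$ is an orthant groupoid, then $\Gamma_0(\FF)$ is of type $F_n$.
\end{lemma}

\begin{proof}
Extend each $L\to\Z^d$ to a finite-index embedding $L\to\Z^{d+e}$. Then $\Zb^d\times\{+\infty\}^e$ is an equivariant retract of $\Zb^{d+e}$. Type $F_n$ passes to retracts, so we may assume that $q\Z^d\subset L\subset\Z^d$ in every component, for some $q\geq1$.

A \emph{brick} is a product of integer points and rays $[qa,+\infty]$ or $[-\infty,qa]$. Up to translation by $L$ there are finitely many \emph{types} of bricks, and we fix a model of each. We \emph{split} a brick by cutting one of its rays into $q$ points and a ray; the last piece has the original type. Partition the unit space $X$ into bricks, so finely that further splitting produces no new types, and consider only these types. Repeating the partition in all layers gives a partition $\D_0$ of $X\times I$.

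A \emph{decomposition} is a set of bisections from model bricks, whose ranges partition $X\times I$, and which agrees with $\D_0$ outside finitely many layers. Write $\D\leq\D'$ if $\D'$ is obtained from $\D$ by finitely many splittings. The group $\Gamma_0(\FF)$ acts on this poset. Any two decompositions can be split to the same fine grid, so the poset is directed, hence contractible.

Let $S$ be the subcomplex of chains whose ends differ by at most $R$ splittings. We show that $S$ is $n$-connected for large $R$. By induction on the splittings, a subdivision of a brick restricts to a subdivision of every piece of any other subdivision. So the common refinement of two subdivisions is their least upper bound. Call $\D\leq\D'$ \emph{elementary} if the subdivision of each brick of $\D$ is refined by the grid obtained by cutting each of its rays once. Below any $\D'>\D$ there is then a largest elementary $\D'_{\rm el}>\D$.

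If $\D<\D'$ is not elementary, then $\D''\geq\D''_{\rm el}\leq\D'_{\rm el}$ contracts the open interval $(\D,\D')$. If it is elementary and longer than $R$, then at least $n+3$ bricks are subdivided. The closed interval is then a product of at least $n+3$ nontrivial intervals, so the open interval is an $(n+2)$-fold suspension and is $n$-connected. The whole complex is obtained from $S$ by attaching closed intervals, in order of length, along the suspensions of the open ones. So $S$ is $n$-connected.

Next we look at stabilizers. The stabilizer of $\D$ permutes its bricks of each type, by eventual translations through whole layers, and contains all finitary such permutations. So each $\D$ is the least vertex of only finitely many orbits of simplices of $S$. Moreover, each simplex stabilizer has a finite-index subgroup of the form
\[ \{(h_1,\ldots,h_k)\in\HH^k \mid (\chi(h_1),\ldots,\chi(h_k))=(b_1u,\ldots,b_ku)\text{ for some }u\in\chi(\HH)\}, \]
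where $b_j\geq1$ and $\chi=(\chi_0,\ldots,\chi_n)$ lists the eventual translations, whose sum is zero.

This group contains the commutator subgroup of $\HH^k$. So it is of type $F_n$ provided that every nonzero real character vanishing on it lies in the invariant $\Sigma^n(\HH^k)$ \cite{Re88}. Write such a character as $\sum_{j,i}a_{ji}\chi_i(h_j)$, with $\max_ia_{ji}=0$ for each $j$, and let $p_j$ be the number of $i$ with $a_{ji}<0$. If $p_j>0$, the $j$th summand lies in $\Sigma^{p_j-1}(\HH)$ \cite{Za17}. The number $\sum_jb_ja_{ji}$ is independent of $i$, hence negative, so $\sum_jp_j\geq n+1$. Meinert's inequality \cite{Ge98} says that a sum of characters from $\Sigma^{p-1}$ and $\Sigma^{p'-1}$ of two factors lies in $\Sigma^{\min(p+p'-1,n)}$ of a product of groups of type $F_n$, where a zero summand counts as $p=0$. So the stabilizers are of type $F_n$.

It remains to handle the set $\mathcal T$ of orbits of vertices. These are also the $N_0(\FF)$-orbits, since on finitely many layers an element of $\HH$ agrees with a finitary permutation. There are finitely many kinds of splitting, say $e$. Each induces a map $\mathcal T\to\mathcal T$, which is invertible because there are always bricks of the right types to merge. These maps commute and act transitively. So $\mathcal T$ is a quotient group of $\Z^e$, and the orbit map $\tau$ is additive when we juxtapose decompositions that differ from $\D_0$ on disjoint layers. Choose a Lipschitz section $s:\mathcal T\to\Z^e$. Let $S_\rho$ be the cocompact subcomplex spanned by the vertices with $\tau$ of word length at most $\rho$.

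Let $f$ map a finite complex of dimension at most $n$ to $S_\rho$, and extend it simplicially over a subdivided cone into $S$. On unused layers, repeatedly splitting one brick for each kind of splitting, or merging bricks into it, gives a monotone map $\sigma$ from any prescribed box of $\Z^e$ to decompositions. It satisfies $\sigma(0)=\D_0$ and $\tau\sigma(v)=[v]$. Extend $\sigma$ over the standard triangulation of $\R^e$, and extend $v=-s\tau f$ linearly from the vertices of the cone.

The juxtaposition of $f$ and $\sigma\circ v$ has uniformly bounded $\tau$, and uses chains of at most $R+e$ splittings. On the base of the cone, $v$ is bounded in terms of $\rho$, so shrinking it linearly to $0$ deforms this map to $f$ with $\tau$ still bounded. Finally, the connectivity of the open intervals lets us push this null-homotopy from chains of at most $R+e$ splittings back into $S$, within the closed intervals. This changes $\tau$ by a bounded amount. So $f$ is null-homotopic in some $S_{\rho'}$ with $\rho'$ independent of $f$, and Brown's criterion applies.
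\end{proof}

\section{Simulating a group with one integer}\label{sec:Sim}

We begin with a standard swindle. For a group $K$, let $D(K)$ be the group of functions $\Z\to K$ that are trivial near $-\infty$ and constant near $+\infty$, extended by the shift $u$. Embed $K$ in $D(K)$ at the origin, and let $D^\infty(K)$ be the union of the iterates. It is elementary over $K$, and recursively presented if $K$ is. If $\phi(k)$ is the function equal to $k$ on the positive integers and trivial elsewhere, then $k=[u,\phi(k)]$. So $D^\infty(K)$ is binate, hence acyclic \cite{Be89}.

It therefore suffices to prove Theorem~\ref{thm:Main} for a recursively presented group $G$ with
\begin{equation}\label{eq:Acyclic}
H_i(G)=0\qquad(1\leq i\leq n+1).
\end{equation}
Fix such a group. A \emph{model of $G$} is a complex in which at least one component has fundamental group $G$ and $n$-connected universal cover, and every component is either of this kind or contractible.

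A \emph{diagram} over a finite simplicial complex $P$ consists of a set $V_t$ for each simplex $t$, and compatible maps $f_{st}:V_t\to V_s$ for $s\subset t$. Its \emph{realization} has a simplex $(t,w)$ for each $w\in V_t$, with faces $(s,f_{st}(w))$. The diagram is \emph{affine} if $V_t=\N^{k_t}$ and the maps are affine. It is \emph{multiplicative} if $V_t=\rho_t+\Z$ with $\rho_t$ rational, and $f_{st}$ is multiplication by a positive integer $\mu_{st}$. A diagram over a finite $\Delta$-complex becomes one over a simplicial complex after two barycentric subdivisions, each new simplex inheriting the set of its carrier.

\begin{lemma}\label{lem:Affine}
Some affine diagram realizes a model of $G$.
\end{lemma}

\begin{proof}
Consider the $\Delta$-complex whose $k$-simplices are the families of words $(w_{ij})_{0\leq i<j\leq k}$ with $w_{ij}w_{jl}=w_{il}$ in $G$. Its fundamental group is $G$. Choosing a word for each element of $G$ cones its universal cover off to the vertex $1$, so it is aspherical. Its set of simplices is r.e. Subdivide its $(n+1)$-skeleton twice, color the vertices by dimension, and code them by natural numbers. After adding isolated vertices, we get a model $\mathcal K$ of $G$ that is an r.e.\ subcomplex of the join of $n+2$ copies of $\N$, and contains all its vertices.

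A simplex of the join with set of colors $c$ is a tuple $\sigma\in\N^c$. For each $c$ with $|c|\geq2$, take a counter machine \cite{Mi67} that accepts if $\sigma\in\mathcal K$ and otherwise runs forever. Define a graph $T_\sigma$ with a vertex $\mathrm{halt}$, vertices $\mathrm{stage}_j$, and vertices $(j,f,\kappa)$, where $j,f\in\N$ and $\kappa$ is any configuration. Its edges are
\begin{align*}
\mathrm{stage}_j&\to(j,j,\text{initial configuration with input }\sigma),\\
(j,0,\kappa)&\to\mathrm{stage}_{j+1},\\
(j,f+1,\kappa)&\to\mathrm{halt}\text{ if $\kappa$ is accepting, and }(j,f,\mathrm{next}(\kappa))\text{ otherwise.}
\end{align*}
Every vertex except $\mathrm{halt}$ has one outgoing edge, there are no directed cycles, and every orbit reaches $\mathrm{halt}$ or a stage vertex. So $T_\sigma$ is a tree if $\sigma\in\mathcal K$. Otherwise it consists of two trees, containing $\mathrm{stage}_0$ and $\mathrm{halt}$ respectively.

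For a vertex $\sigma$ let $Z_\sigma$ be a point. In general, let $\partial Z_\sigma$ be the union of the $Z_\tau$ over the proper faces $\tau$. Form $Z_\sigma$ from $\partial Z_\sigma\times T_\sigma$ by coning off $\partial Z_\sigma\times\{\mathrm{halt}\}$, and identify $\partial Z_\sigma$ with $\partial Z_\sigma\times\{\mathrm{stage}_0\}$. Up to homotopy, this step cones off $\partial Z_\sigma$ if $\sigma\in\mathcal K$, and adds an isolated point otherwise. By induction on dimension, $Z=\bigcup Z_\sigma$ is homotopy equivalent to the disjoint union of $\mathcal K$ and a discrete set.

The cells of the graphs $T_\sigma$ form finitely many families, parametrized by $\sigma$ and further natural numbers; a zero test gives two families, in which the counter is $0$ and $i+1$. The incidence maps are affine and preserve $\sigma$. By induction, the cells of the regular complex $Z$ also form finitely many families $\N^k$ with affine incidence maps. Now subdivide barycentrically.
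\end{proof}

\begin{lemma}\label{lem:Mult}
Some multiplicative diagram realizes a model of $G$.
\end{lemma}

\begin{proof}
We first pass to bounded geometry, and then use Minsky's coding by prime powers. Take the affine diagram of Lemma~\ref{lem:Affine}, and write $f'_{st}$ for the linear part of $f_{st}$. All coefficients are nonnegative.

Let $W_s$ have as vertices the pairs $(t,x)$ with $t\supset s$ and $x\in\bigoplus_{t'\supset s}V_{t'}$. The \emph{value} of such a pair is $f_{st}(0)+\sum_{t'}f'_{st'}(x_{t'})\in V_s$. A simplex is a set of pairs of equal value, on which each coordinate outside $x_s$ varies by at most a constant $b_s\geq1$. Since $x_s$ is determined by the value and the other data, it also varies boundedly. So we can choose the $b_s$ by downward induction so that $W_t\subset W_s$ for $s\subset t$. This inclusion induces $f_{st}$ on values.

The part of $W_s$ with a given value is contractible. Indeed, on a finite subcomplex we can replace $t$ by $s$, and then truncate the coordinates outside $x_s$ at $j,j-1,\ldots,0$, always adjusting $x_s$. This is a sequence of contiguous maps ending in a constant. Hence $W=\bigcup_t t\times W_t$ is homotopy equivalent to the realization.

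Code the vertices of $W$ by vectors in some $\N^d$, using bounded coordinates for the finite data. There is $b$ such that simplices have diameter at most $b$, and being a simplex depends only on the shape of the set up to translation and on its coordinatewise minimum truncated at $b$.

Take distinct odd primes $p_1,\ldots,p_d$. For each odd integer $c$ prime to them, place a copy of $W$ in the odd integers by $x\mapsto c\prod p_i^{x_i}$. The union of these disjoint copies is a model of $G$. Order the vertices of each simplex by absolute value, and write it as $(wq_0,\ldots,wq_k)$, where the $q_i$ are positive integers with greatest common divisor $1$. Only finitely many tuples $(q_i)$ occur, and being a simplex depends only on this tuple and on $w$ modulo $Q=2\prod p_i^b$. Face maps multiply $w$ by positive integers. So the pairs consisting of a tuple and a residue index a multiplicative diagram, with parameter $w/Q$.
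\end{proof}

\section{The system $\GG$ and its stabilizers}\label{sec:System}

\subsection{The construction}

Fix the multiplicative diagram of Lemma~\ref{lem:Mult}, over a complex $P$ with vertex set $\V$, and let $Z$ be its realization. We use the cubical form of $P$,
\[ B=\{y\in[0,1]^\V\mid \max y=1,\ \mathrm{supp}(y)\in P\}, \]
and put $t(y)=\{a\in\V\mid y_a>1/4\}$.

Fix $M>r_*(|\V|+1)$. The set $C$ of \emph{counters} consists of the triples $c=(a_c,t_c,i)$ with $a_c\in t_c\in P$ and $1\leq i\leq M$. Choose distinct rationals $\epsilon_c\in(0,1/4)$. The counter $c$ is \emph{active} at $y$ if
\[ y_{a_c}\geq1-\epsilon_c\quad\text{and}\quad y_b\leq\epsilon_c\text{ for all }b\notin t_c. \]
Let $C_y$ be the set of counters active at $y$. It contains the triples $(a,\mathrm{supp}(y),i)$ with $y_a=1$, so $|C_y|\geq M$. If $c\in C_y$ then $t(y)\subset t_c$, so we can define
\[ \lambda_y(x)=\sum_{c\in C_y}\mu_{t(y)t_c}\,x_c. \]

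Let $\overline\R$ be the disjoint union of $\R$ and two copies of $\R/\Z$, placed at $+\infty$ and $-\infty$. Each fiber of $\overline\R\to\R/\Z$ is a copy of $\Zb$. Define
\begin{align*}
\Theta&=\{(y,x)\in B\times(\R/\Z)^C\mid x_c=0\text{ for }c\notin C_y,\ \lambda_y(x)\equiv\rho_{t(y)}\bmod1\},\\
Y&=\{(y,x)\in B\times\overline\R^C\mid x_c=0\text{ for }c\notin C_y,\ (y,x\bmod1)\in\Theta\}.
\end{align*}
Since $\mu_{st}V_t\subset V_s$, both spaces have the following property:
\begin{equation}\label{eq:Mono}
\text{if $C_y\subset C_{y'}$ and $t(y)\supset t(y')$, the fiber over $y$ lies in the fiber over $y'$.}
\end{equation}

Put a grid of mesh $1/\ell$ on $[0,1]^\V\times(\R/\Z)^C$, with $1/4$ and all the $\epsilon_c$ on the grid. A \emph{box} is a product of closed grid intervals, possibly degenerate, of at most $r_*$ steps each. Its \emph{diameter} is the largest number of steps. Choose $\ell>8r_*$ so large that such an interval contains at most one of the numbers $\epsilon_c,1-\epsilon_c$, and that each $\lambda_y$ varies by less than $1$ on a box.

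The open grid cubes cut $\Theta$ into finitely many convex cells, and these lift to a cell structure on $Y$. Let $X$ be the vertex set of $Y$. Over each vertex $(y,x)$ of $\Theta$ it is a copy of $\Zb^{C_y}$, and we give it the resulting compact topology. Thus $X$ is countable, and a counter is observed through the usual half-line cover of a single marked point of $\Z$.

Let $\GG$ be the fundamental groupoid of $Y$ with base points $X$. An edge path in $\Theta$ lifts to $Y$ from a clopen set of initial points, and we declare the set of its lifts to be a compact bisection. A homotopy between two lifts uses finitely many cells, so it persists at nearby points. This makes $\GG$ \'etale. Our group is $\Gamma=\Gamma(\GG)$.

\subsection{The group $\Gamma$ is elementary over $G$}

\begin{lemma}\label{lem:Leaves}
The part of $Y$ where all counters are finite is a model of $G$. The rest of $Y$ has finitely many components. These are aspherical, and their fundamental groups inject into $\pi_1((\R/\Z)^C)=\Z^C$.
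\end{lemma}

\begin{proof}
Call the first part $Y_0$. Its fiber over $y$ is a union of affine hyperplanes $\lambda_y(x)=w$, one for each $w\in V_{t(y)}$. Collapsing these to points gives a map to a space $Z'=\bigcup_y\{y\}\times V_{t(y)}$. By induction over the grid cubes, it is a homotopy equivalence over every subcomplex of $B$.

Let $s\subset t(y)$ be nonempty. Move $y$ to the indicator function of $s$, by first raising the coordinates in $s$ to $1$ and then lowering the others to $0$. Along the way $t(y)$ only decreases. So the part of $Z'$ over the open set $\{y\mid s\subset t(y)\}$ deformation retracts to $V_s$. The same is true of the part of $Z$ over the open star of $s$. Thus the map $Z'\to Z$ that collapses coordinates in $[0,1/4]$ to $0$ is a homotopy equivalence over all open stars, and hence globally.

Now prescribe a nonempty set $S$ of infinite counters, together with their signs. Let $B_S=\{y\mid S\subset C_y\}$, and suppose it is nonempty. The corresponding part of $Y$ is the quotient of $Y_0|_{B_S}$ by the free translation action of $\Z^S$. For $s=\{a_c\mid c\in S\}$, the deformation above preserves $B_S$. So $Y_0|_{B_S}$ has contractible components, indexed by $V_s$. The generator $c$ of $\Z^S$ translates $V_s$ by $\mu_{st_c}\neq0$, so there are finitely many orbits of components.
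\end{proof}

In particular, every component of $Y$ has $n$-connected universal cover. Also, a nontrivial loop at a non-isolated point of $X$ has nonzero class in $\Z^C$, so it is not a limit of units. Thus $\GG$ is Hausdorff.

\begin{lemma}\label{lem:Elementary}
The group $\Gamma$ contains $G$ and is elementary over $G$. The module $H_i(N(\GG))$ is small for $i\leq n+1$.
\end{lemma}

\begin{proof}
Let $x$ be an isolated point with isotropy group $G$. For $g\in G$, the element acting by $g$ at $(x,i)$ and by $g^{-1}$ at $(x,j)$ is a product of two transpositions. Taking commutators of such elements with different $j$, and using that $G$ is perfect, we see that $N_0(\GG)$ contains the copy of $G$ at $(x,i)$.

Let $X_j\subset X$ be the closed invariant set where at least $j$ counters are infinite. Then $X_j\setminus X_{j+1}$ is discrete. Let $Q_j$ consist of the elements of $N_0(\GG)$ that are the identity over $X_j$. An element of $Q_{j+1}$ is the identity near $X_{j+1}$, hence at all but finitely many points of $X_j\times I$. So $Q_{j+1}/Q_j$ embeds in a direct sum of restricted wreath products of isotropy groups with finitary symmetric groups. The isotropy groups are $G$ or abelian. So $N_0(\GG)$, $N(\GG)$ and $\Gamma$ are elementary over $G$.

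In degrees $1,\ldots,n+1$, the homology of $\GG$ restricted to $X\setminus X_1$ vanishes by \eqref{eq:Acyclic}. The other strata have finitely many orbits, with finitely generated abelian isotropy. By the long exact sequences, $H_i(\GG)$ is finitely generated in these degrees, and Lemma~\ref{lem:Homology} applies.
\end{proof}

\section{Few counters do not see the computation}\label{sec:Local}

A \emph{patch} is a finite family of pairwise disjoint boxes of positive diameter, possibly empty. Order patches by inclusion of their unions. Let $\A_r$ be the set of patches contained in a patch whose diameters sum to at most $r$. Meets are given by intersecting boxes and discarding single points. Repeatedly replacing two intersecting boxes by their bounding box does not increase the sum of diameters. So elements of $\A_r$ and $\A_s$ have an upper bound in $\A_{r+s}$. Let $\GG_\alpha$ consist of the units and the arrows represented by paths lying over $\alpha$.

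Let $\bar\alpha$ be the finest family of disjoint boxes in $[0,1]^\V$ that covers the projection of $\alpha$ and all grid points. Let $\overline\GG_\alpha\supset\GG_\alpha$ consist of the arrows represented by paths whose $y$-coordinate stays in $\bar\alpha$. Let $F_\alpha$ be the set of counters whose activity is not constant on some box of $\bar\alpha$. By the choice of $\ell$, at most $|\V|$ counters change activity in one box, so $|F_\alpha|\leq r|\V|$ for $\alpha\in\A_r$.

Whether a path over $\bar\alpha$ lifts depends only on the counters in $F_\alpha$. So for any $F\subset C$ we can forget the integer parts of the counters outside $F\cup F_\alpha$, remembering the class in $(\R/\Z)^C$ of each path. This gives quotient groupoids $\GG_{\alpha,F}$ and $\overline\GG_{\alpha,F}$. Pulling back bisections, we obtain subgroups
\[ \Gamma(\GG_\alpha)\ \geq\ \Gamma(\GG_{\alpha,F})\ \leq\ \Gamma(\overline\GG_{\alpha,F}) \]
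of $\Gamma$, all monotone in $\alpha$ and $F$.

\begin{lemma}\label{lem:Local}
Let $r\leq r_*$.
\begin{enumerate}
\item The $\GG_\alpha$ satisfy the hypotheses of Lemma~\ref{lem:Particle}, and $H_i(N(\GG_\alpha))=0$ for $1\leq i\leq n+1$.
\item For each $\alpha\in\A_r$, the conclusion of Lemma~\ref{lem:Few} holds for $N(\GG_\alpha)$ and its subgroups $N(\GG_{\alpha,F})$.
\item If $\alpha\in\A_r$ and $|F|\leq r$, then $\overline\GG_{\alpha,F}$ is an orthant groupoid.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a box in $[0,1]^\V$ that meets $B$, let $y^*$ be its corner that takes the upper endpoint of each interval contained in $(1/2,1]$, and the lower endpoint of each other interval. If we move a point $y\in B$ of the box linearly to $y^*$, then it stays in $B$, the set $C_y$ increases, and $t(y)$ decreases. By \eqref{eq:Mono}, this deformation lifts to $\Theta$ and to $Y$ with $x$ fixed. In particular, the intersection of $\Theta$ with a box is empty or contractible, since it deforms to a convex set.

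For the first item, call a component of the part of $Y$ over a box $\beta$ a \emph{plaque}. Lift the circle coordinates of $\beta$ to $\R$, lifting $0$ to $0$. Points over $\beta$ then have a well-defined integer part $\xi\in\Zb^C$. Those with a given $\xi$ project homeomorphically onto $\Theta\cap\beta'$, where $\beta'$ is the sub-box on which all counters with $\xi_c\neq0$ are active. So plaques are contractible subcomplexes determined by $\xi$, and a nonempty intersection of plaques is a plaque.

It follows that $\GG_\alpha\cap\GG_{\alpha'}=\GG_{\alpha\wedge\alpha'}$, and that $\GG_\alpha$ is a pullback of a space. For such a groupoid every bisection supported on finitely many layers is a product of transpositions, so the intersection formula passes to $N(\cdot)$. The homology vanishes by Lemma~\ref{lem:Homology}. The lifts of the plaques over boxes of diameter at most $r$ form a good cover of the universal cover of the component of $x$. This cover has the same nerve as the cover of $\Lambda_r^x$ by the simplices on their vertex sets. So $\Lambda_r^x$ is $n$-connected by Lemma~\ref{lem:Leaves}.

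For the second item, the description of plaques gives
\[ N(\GG_\alpha)=\prod_\beta C(\Zb^{C_\beta},A_\beta). \]
Here $\beta$ ranges over the boxes of $\alpha$ that meet $\Theta$ and over the remaining vertices of $\Theta$, and $C_\beta$ is the set of counters outside $F_\alpha$ that are active on $\beta$. The group $A_\beta$ is $N(\cdot)$ of a pullback of a space, so Lemma~\ref{lem:Homology} applies to it. The subgroup $N(\GG_{\alpha,F})$ consists of the functions depending only on the variables in $F$. Setting the variables outside $C_\beta$ to zero in the factor $\beta$ exhibits this family of groups as a retract of the corresponding family in $C(\Zb^C,\prod_\beta A_\beta)$. Now apply Lemma~\ref{lem:Few}.

For the third item, consider one box of $\bar\alpha$. The fiber of $\Theta$ over $y^*$ is a finite union of cosets of the torus with fundamental group $L=\ker\lambda_{y^*}\cap\Z^{C_{y^*}}$. By the deformation, over this box $\overline\GG_\alpha$ is a finite union of pullbacks of $L\ltimes\Zb^{C_{y^*}}$, along clopen sets defined by counters in $F_\alpha$. So $\overline\GG_{\alpha,F}$ is there a finite union of pullbacks of $L\ltimes\Zb^E$, where $E=(F\cup F_\alpha)\cap C_{y^*}$.

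We have $|E|<M\leq|C_{y^*}|$, and all coefficients of $\lambda_{y^*}$ are nonzero. So a counter outside $E$ can compensate any translation from a finite-index subgroup of $\Z^E$. In other words, $L\to\Z^E$ has finite cokernel.
\end{proof}

\section{The group $\Gamma$ is of type $FP_n$}\label{sec:FP}

Let $\Delta_r$, $\Delta_r'$ and $\Delta_r''$ be the coset complexes in $\Gamma$ of the families $\Gamma(\GG_\alpha)$, $\Gamma(\GG_{\alpha,F})$ and $\Gamma(\overline\GG_{\alpha,F})$ respectively, where $\alpha\in\A_r$ and $|F|\leq r$. They are connected, and there are equivariant maps
\[ \Delta_r\longleftarrow\Delta_r'\longrightarrow\Delta_r''. \]
The idea is that the left complex has good homology and the right one has good stabilizers.

\begin{lemma}\label{lem:Small}
For $1\leq k\leq n$, the tower $H_k(\Delta_r')$ is essentially small, with $\Gamma$ acting through $\langle\delta\rangle$.
\end{lemma}

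\begin{proof}
By Lemmas~\ref{lem:Particle} and~\ref{lem:Local}, $N(\GG)$ acts essentially trivially on $H_k(\Delta_r)$. So does the kernel of $\Gamma\to\langle\delta\rangle$, because on a finite subcomplex each of its elements acts like an element of $N(\GG)$. By Lemmas~\ref{lem:Coinv} and~\ref{lem:Elementary}, $H_k(\Delta_r)$ is essentially small.

The complex $\Delta_r'$ is the homotopy colimit, over the poset $\Delta_r$, of the coset complexes of Lemma~\ref{lem:Local}(2). In the associated spectral sequence, row $0$ is $H_*(\Delta_r)$, and rows $1,\ldots,n$ are essentially zero. So the kernel of $H_k(\Delta_r')\to H_k(\Delta_r)$ is essentially zero, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:FP}
Every small module is of type $FP_n$ over $\Gamma$. In particular, $\Gamma$ is of type $FP_n$.
\end{lemma}

\begin{proof}
Fix a directed system of $\Gamma$-modules $M_\lambda$ with limit zero. For a module or chain complex $\mathcal C$, put $E^k(\mathcal C)=\varinjlim\mathrm{Ext}^k_{\Z\Gamma}(\mathcal C,M_\lambda)$. We show by induction on $k\leq n$ that $E^k(W)=0$ for all small $W$ simultaneously.

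By Lemmas~\ref{lem:Local}(3), \ref{lem:Orthant} and~\ref{lem:HNN}, $W$ is of type $FP_n$ over every cell stabilizer of the cocompact complex $\Delta_r''$. So the modules $C_j(\Delta_r'';W)$ are of type $FP_n$, and $E^k(C_*(\Delta_r'';W))=0$. The augmentation $C_*(\Delta_r';W)\to W$ factors through this complex, so it induces zero on $E^k$. If $\mathcal C_r$ is its kernel, the connecting map
\[ E^{k-1}(\mathcal C_r)\longrightarrow E^k(W) \]
is therefore onto, for every $r\leq r_*$.

The group $E^{k-1}(\mathcal C_r)$ has a natural filtration whose quotients are subquotients of $E^{k-1-q}(H_q(\Delta_r';W))$, $1\leq q\leq k-1$. By Lemma~\ref{lem:Small} and universal coefficients, $H_q(\Delta_r';W)\to H_q(\Delta_{f(r)}';W)$ factors through an extension of small modules. By induction it induces zero on $E^{k-1-q}$.

So restriction from $f(r)$ to $r$ is zero on all quotients of the filtration, and a composition of $k$ such restrictions is zero. Thus $E^{k-1}(\mathcal C_{r_*})\to E^{k-1}(\mathcal C_1)$ is zero. The surjection $E^{k-1}(\mathcal C_{r_*})\to E^k(W)$ factors through this map, so $E^k(W)=0$.
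\end{proof}

\section{The group $\Gamma$ is finitely presented}\label{sec:Pres}

\begin{lemma}\label{lem:Pres}
The group $\Gamma$ is finitely presented.
\end{lemma}

\begin{proof}
The idea is to find a finitely presented cover whose kernel is both abelian and perfect. Let $\widetilde\Gamma$ be the colimit of the groups $\Gamma(\overline\GG_{\alpha,F})$ with $\alpha\in\A_{r_*}$ and $|F|\leq r_*$. This is a finite colimit of finitely presented groups, so it is finitely presented, and it maps onto $\Gamma$.

The subgroups $\Gamma(\GG_{\alpha,F})$ lift compatibly to $\widetilde\Gamma$. For fixed $\alpha$, those with $|F|\leq1$ generate $\Gamma(\GG_\alpha)$. By the statement about $\pi_1$ in Lemma~\ref{lem:Local}(2), all relations between them hold in $\widetilde\Gamma$. So the groups $\Gamma(\GG_\alpha)$ lift compatibly, and we get homomorphisms
\[ \mathrm{colim}_{\A_1}\Gamma(\GG_\alpha)\longrightarrow\mathrm{colim}_{\A_{r_*}}\Gamma(\GG_\alpha)\longrightarrow\widetilde\Gamma\longrightarrow\Gamma. \]
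The composition is onto. After adding to $\widetilde\Gamma$ finitely many relations that hold in $\Gamma$, we may therefore assume that the first group maps onto $\widetilde\Gamma$. The kernel of $\widetilde\Gamma\to\Gamma$ is then the image of $\pi_1(\Delta_1)$, which is abelian by Lemma~\ref{lem:Particle}.

Since $\Gamma$ is of type $FP_2$, the abelianization of this kernel is a finitely generated $\Gamma$-module. So finitely many further relations kill the kernel.
\end{proof}

Lemmas~\ref{lem:Elementary}, \ref{lem:FP} and~\ref{lem:Pres}, applied to $G=D^\infty(K)$, prove Theorem~\ref{thm:Main}.

\section{Arbitrary countable groups}\label{sec:Countable}

\begin{proof}[Proof of Theorem~\ref{thm:FP}]
The idea is to treat all countable groups at once, and then select one by dividing by an acyclic subgroup. Let $F$ be the free group of countably infinite rank, and let $\Omega\subset\{0,1\}^F$ be the effectively closed set of its normal subgroups. Let $\mathfrak B$ be the bundle of groups over $\Omega$ with fiber $D^\infty(F/Q)$ at $Q$, topologized by the sections coming from $D^\infty(F)$. Such a section is trivial on a clopen set, so $\mathfrak B$ is a groupoid in our sense. Its fibers are acyclic, so its homology over any clopen set vanishes in positive degrees.

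By Lemma~\ref{lem:Homology}, the group $G=N(\mathfrak B)$ satisfies \eqref{eq:Acyclic}. It is recursively presented: a word is trivial exactly when a computable clopen set misses $\Omega$, and by compactness this condition is r.e. Write $K=F/Q$. Evaluation at $Q$ maps $G$ onto $N(D^\infty(K))$, which contains $K$ and is elementary over $K$ as in Lemma~\ref{lem:Elementary}. The kernel $R$ is the directed union of the groups $N(\mathfrak B|_U)$ over clopen sets $U\not\ni Q$. So $H_i(R)=0$ for $1\leq i\leq n+1$.

Construct $\GG$ and $\Gamma$ from $G$. Each orbit of isolated points with isotropy $G$ carries copies of $R$, at all of its points and in all layers. Their direct sum $R_0\leq N_0(\GG)$ is normal in $\Gamma_0(\GG)$, and an element of $\Gamma_0(\GG)$ lies in $R_0$ if and only if its image under $\delta$ does. So $R_\infty=\bigcup_j\delta^{-j}R_0\delta^j$ is normal in $\Gamma$, and $H_i(R_\infty)=0$ for $1\leq i\leq n+1$.

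Taking $R_\infty$-coinvariants of a free resolution shows that $\Gamma/R_\infty$ is of type $FP_n$. The proof of Lemma~\ref{lem:Elementary} shows that it contains $G/R$ and is elementary over $G/R$, hence over $K$.
\end{proof}

\end{document}
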